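# The sharp Falconer threshold for triangles, simplices and rigid point configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge d\ge2$. We prove that a compact set $E\subset\mathbb R^d$ with $\dim_H E>d-\frac{d-1}{k}$ determines a positive measure set of congruence classes of $(k+1)$-point configurations, and that this can fail when equality holds. In particular, the threshold is $3/2$ for triangles in the plane, $7/3$ for tetrahedra in $\mathbb R^3$, and $d-1+\frac1d$ for $d$-simplices in $\mathbb R^d$. The proof composes rigid motions with random reflections, which turns the problem into an incidence problem for hyperplanes.

## 1. Introduction

A Falconer type problem asks for the critical dimension above which the image of a product of fractal sets under a given map must have positive measure. M.-Q. Pham [P] found sharp answers for maps that can be rewritten as projections, including distances with pins in a hyperplane. Falconer's distance conjecture itself has since been proved [O]; see also [BIY, ILLLR].

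We treat the corresponding problem for several points. For compact $E\subset\mathbb R^d$, put
$$T_k(E)=\{(|x_i-x_j|)_{0\le i<j\le k}:x_0,\dots,x_k\in E\}.$$
For $k\ge d$, the set $T_k(\mathbb R^d)$ has dimension $N=dk-\binom d2$. Let $\alpha_{k,d}$ be the infimum of those $\alpha$ for which $\dim_H E>\alpha$ forces $\mathcal H^N(T_k(E))>0$. When $k=d$, this is positivity of Lebesgue measure in $\mathbb R^{\binom{d+1}2}$.

### Previous results

Greenleaf and Iosevich [GI] proved $\alpha_{2,2}\le7/4$. Greenleaf, Iosevich, Liu and Palsson [GILP] proved $\alpha_{2,2}\le8/5$ and $\alpha_{d,d}\le\frac{d^2+1}{d+1}$. Inserting the spherical decay estimate of Du and Zhang [DZ] into their argument gives $\alpha_{k,d}\le\frac{d^2k}{dk+d-1}$.

The lower bounds in [GILP] are $\alpha_{d,d}\ge d-1$ and $\alpha_{2,2}\ge3/2$, the latter due to Erdoğan and Iosevich. That paper also raises the question whether $\alpha_{3,3}>2$. For $k>d$, Chatzikonstantinou, Iosevich, Mkrtchyan and Pakianathan [CIMP] proved $d-\binom d2/k\le\alpha_{k,d}\le d-\frac1{k+1}$.

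To my knowledge, $\alpha_{k,d}$ was not known for any $k\ge d\ge2$.

### New results

**Theorem 1.** *Let $k\ge d\ge2$ and let $E\subset\mathbb R^d$ be compact.*

*(a) If $\dim_H E>d-\frac{d-1}k$, then $\mathcal H^N(T_k(E))>0$.*

*(b) If $d-1+\frac1d<\dim_H E\le d-\frac{d-1}k$, then $\dim_H T_k(E)\ge k\dim_H E-\binom{d-1}2$.*

*(c) Both statements are sharp. For every $\alpha\in(d-1,d)$ there is a compact set $E$ of dimension $\alpha$ with $\mathcal H^{k\alpha-\binom{d-1}2}(T_k(E))=0$.*

*In particular, $\alpha_{k,d}=d-\frac{d-1}k$, and (a) fails at the endpoint.*

| Configuration | Previous range for the threshold | Exact value |
|---|---|---|
| Triangles in $\mathbb R^2$ | $[3/2,\ 8/5]$ | $3/2$ |
| Tetrahedra in $\mathbb R^3$ | $[2,\ 27/11]$ | $7/3$ |
| $d$-simplices in $\mathbb R^d$, $d\ge3$ | $[d-1,\ \frac{d^3}{d^2+d-1}]$ | $d-1+\frac1d$ |

The same sharp threshold follows for every generically rigid graph on $k+1$ vertices (Section 5). We do not determine the threshold for $1<k<d$.

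Throughout the paper,
$$n=d-1,\qquad 0<\kappa\le\frac nd,\qquad s=d-\kappa,\qquad q=\frac n\kappa,\qquad p=q+1.$$
Note that $s\ge\frac{d+1}2$. Let $G$ be the group of isometries $gx=Ox+z$ of $\mathbb R^d$, with its bi-invariant Haar measure $dg=dO\,dz$. Our main estimate is the following.

**Theorem 2.** *Let $\mu\ne0$ be a measure on $[0,1/d]^d$ with $\mu(B(x,r))\le r^\alpha$ for all $x,r$, where $\alpha>s$. There is a compact set $E_0\subset\operatorname{supp}\mu$ with $\mu(E_0)>0$ such that, for $\nu=\mu|_{E_0}$, the function*
$$f_\delta(g)=\delta^{-d}\int\nu(B(gx,\delta))\,d\nu(x)$$
*satisfies $\int_Gf_\delta^p\,dg\lesssim_\varepsilon\delta^{-\varepsilon}$ for all $\varepsilon>0$ and dyadic $\delta\le1$.*

### Method and credits

The reduction to moments on $G$ is from [GILP], in the spirit of Elekes and Sharir. The main new step is to bound $f_\delta(g)$ by an average of Radon transforms of the intersection measures associated with $gR$, where $R$ is a random reflection. This randomness also forces non-concentration in thin boxes (Section 4). Under that condition we prove an $L^p$ incidence theorem (Section 3).

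The only deep input is the planar Furstenberg theorem of Ren and Wang [RW]. We do not use [O]. Section 3 uses induction on scales in the style of Orponen and Shmerkin [OS]. Related planar incidence bounds are due to Demeter–Wang [DW], Wang–Wu [WW] and Demeter–O'Regan [DO].

**Notation.** We write $|m|$ for the total mass of a measure and $\ell(Q)$ for the side length of a cube. Balls are closed, and sums over scales are dyadic. The notation $A\lessapprox B$ means $A\le C(\log(2/\delta))^CB$. Constants may depend on fixed parameters, but never on $\delta$.

## 2. A Furstenberg estimate for hyperplanes

Let $\mathcal D_\delta$ be the set of dyadic $\delta$-cubes in $[0,1)^n$, and let $a_\theta$ be the lowest corner of $\theta\in\mathcal D_\delta$. For $x=(x',x_d)\in\mathbb R^d$, put
$$\pi_a(x)=x_d-a\cdot x',\qquad\pi_\theta=\pi_{a_\theta}.$$

A **$\delta$-system** consists of a finite measure $m$ on $[0,1)^d$ and Borel sets $X_\theta\subset[0,1)^d$ indexed by $\theta\in\mathcal D_\delta$. Its direction sets and its set of **slabs** are
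$$\Theta_x=\{\theta:x\in X_\theta\},\qquad \mathcal S=\{(\theta,I):I\text{ is a dyadic }\delta\text{-interval meeting }\pi_\theta X_\theta\}.$$
A nonempty set $\Theta\subset\mathcal D_\delta$ is **$u$-spread** if every dyadic cube $\omega$ with $\delta\le\ell(\omega)\le1$ contains at most $\ell(\omega)^u\#\Theta$ of its elements.

**Proposition 3.** *Fix $0<u\le n$ and put*
$$\phi=\frac{n-u}q=\kappa\Big(1-\frac un\Big),\qquad v=1+u-\phi.$$
*Suppose a $\delta$-system satisfies $m(B(x,r))\le r^{d-2\kappa}$ for all $x$ and $r\ge\delta$, and $\Theta_x$ is $u$-spread for $m$-almost every $x$. Then*
$$\#\mathcal S\gtrsim_\varepsilon\delta^{-v+\varepsilon}|m|.$$

We may assume that $m\neq0$ and that $\delta$ is small. The hypothesis $\kappa\le n/d$ gives $\kappa/n\le1/2$ and $\kappa(1+u/n)\le(n+u)/d\le\max(1,u)$. Consequently,
$$\phi\ge\max\{0,\ \kappa-u/2,\ 2\kappa-\max(1,u)\}.\tag{1}$$

### 2.1. The planar input

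Write $|A|_\delta$ for the $\delta$-covering number. A nonempty bounded set $A$ is a $(\delta,t,C)$-set if $|A\cap B(x,r)|_\delta\le Cr^t|A|_\delta$ for all $x$ and $\delta\le r\le1$. A dyadic $\delta$-tube is the union of the lines $y=ax+b$ with $(a,b)$ in a dyadic $\delta$-square of $[-1,1]\times\mathbb R$. We identify it with that square.

**Theorem (Ren–Wang [RW, Theorem 4.1]).** *Let $0<u\le1$, $0<t\le2$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,t,\delta^{-\eta})$-set of dyadic $\delta$-squares in $[0,1)^2$, and let $\mathcal T$ be a family of dyadic $\delta$-tubes. Suppose each square of $\mathcal P$ meets every tube of some $(\delta,u,\delta^{-\eta})$-subset of $\mathcal T$ with $\sim M$ elements. Then*
$$\#\mathcal T\gtrsim_\varepsilon\delta^{-\min\{t,(u+t)/2,1\}+\varepsilon}M.$$

Let $H^t(A)$ be the minimum of $\sum\ell(Q)^t$ over covers of $A$ by dyadic cubes with $\delta\le\ell(Q)\le1$. By the discrete Frostman lemma [FO, Appendix], a bounded set with $H^t(A)\gtrapprox1$ contains a $(\delta,t,C)$-set with $C\lessapprox1$.

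**Lemma 4.** *Let $0<u\le1$ and $0<t\le2$. Let $m$ be a measure carried by $P\subset[0,1)^2$, with $m(B(x,r))\lessapprox r^t$ for $r\ge\delta$. For $x\in P$, let $A_x$ be a subset of a fixed bounded interval with $H^u(A_x)\gtrapprox1$. Then*
$$\big|\{(a,x_2-ax_1):x\in P,\ a\in A_x\}\big|_\delta\gtrsim_\varepsilon\delta^{-u-\min\{t,(u+t)/2,1\}+\varepsilon}|m|.$$

*Proof.* After dividing $m$ by a logarithmic factor, we may assume $m(B(x,r))\le r^t$ and $0<|m|\le1$. Let $J=\lceil1/|m|\rceil$. Let $\bar m$ be the sum of the translates of $m$ by independent uniform vectors $z_1,\dots,z_J\in[0,1)^2$. For each $i$, each $x\in P$ and $\delta\le r\le2$,
$$\mathbb E\,\bar m(B(x+z_i,r))\le r^t+J|m|\pi r^2\lesssim r^t.$$
By Markov's inequality, with probability at least $1/2$ we have $\bar m(B(x+z_i,r))\lessapprox r^t$ for all these $r$. For some choice of translations, the points with this property therefore have $\bar m$-measure at least $1/2$. Hence $H^t(\bigcup_i(P+z_i))\gtrapprox1$.

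Translate the lines along with the points. Apply the discrete Frostman lemma to the points and to their slope sets, and pigeonhole the number $M\gtrapprox\delta^{-u}$ of slopes. After a fixed rescaling of the axes, the Ren–Wang theorem applies. Each translation acts on line parameters by a uniformly bi-Lipschitz map, so dividing the resulting bound by $J$ proves the lemma. ∎

### 2.2. Proof of Proposition 3 for $u\le1$

Put $t=2-2\kappa$. By (1),
$$u+\min\{t,(u+t)/2,1\}=1+u-\max\{2\kappa-1,\kappa-u/2,0\}\ge v.$$
For $d=2$, Lemma 4 finishes the proof. For $d\ge3$ we pass to a random planar slice. A reduction to the plane was used for exceptional sets of projections in [C+].

Write $x=(x_1,x'',x_d)$ and $a=(a_1,a'')$. Choose $e,c$ independently and uniformly in $[0,\frac1{2d}]^{d-2}$, and set
$$b(x)=x''-x_1e-x_dc,\qquad\Sigma(a)=\frac{a_1+a''\cdot e}{1-a''\cdot c}.$$
For $a\in[0,1)^n$ we have $1-a''\cdot c\in[\frac12,1]$, and
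$$\pi_a(x)=(1-a''\cdot c)\big(x_d-\Sigma(a)x_1\big)-a''\cdot b(x).\tag{2}$$
Moreover,
$$\mathbb P\big(|b(x)-b(y)|\le r\big)\lesssim\Big(\frac r{|x-y|}\Big)^{d-2},\qquad \mathbb P\big(|\Sigma(a)-\Sigma(\bar a)|\le r\big)\lesssim\frac r{|a-\bar a|}.\tag{3}$$

For the first bound in (3), put $z=x-y$. If $\max(|z_1|,|z_d|)\ge|z|/4$, use the randomness of $e$ or $c$. Otherwise $|b(z)|\ge|z|/2$. For the second bound, fix $c$. The map $a\mapsto\tilde a=a/(1-a''\cdot c)$ is uniformly bi-Lipschitz, and $\Sigma(a)=\tilde a_1+\tilde a''\cdot e$. The same dichotomy applies.

Fix $x$ with $\Theta_x$ spread. Summing (3) over dyadic annuli gives, for $r\ge\delta$,
$$\mathbb E\,m\{y:|y-x|\le r,\ |b(y)-b(x)|\le d\delta\}\lesssim\delta^{d-2}r^t.$$
Likewise, for $\theta\in\Theta_x$, the expected proportion of $\bar\theta\in\Theta_x$ with $|\Sigma(a_\theta)-\Sigma(a_{\bar\theta})|\le r$ is $\lessapprox r^u$. Here we use $u\le1$. By Markov's inequality, both of the following hold with probability at least $1/2$:

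1. $m\{y:|y-x|\le r,\ |b(y)-b(x)|\le d\delta\}\lessapprox\delta^{d-2}r^t$ for all $r\ge\delta$.
2. For at least half of the $\theta\in\Theta_x$, the above proportion is $\lessapprox r^u$ for all $r\ge\delta$. In particular, $H^u(\{\Sigma(a_\theta):\theta\in\Theta_x\})\gtrapprox1$.

Fix $e,c$ so that these properties hold on a set of measure at least $|m|/2$. That set has a subset $Z$ with $m(Z)\gtrsim\delta^{d-2}|m|$ on which $b$ takes values in a single $\delta$-cube.

Push $\delta^{2-d}m|_Z$ forward by $x\mapsto(x_1,x_d)$. Points of $Z$ whose images are within $r\ge\delta$ are themselves within $O(r)$. Thus the image measure satisfies the hypotheses of Lemma 4 and has mass $\gtrsim|m|$.

By (2), a slab $(\theta,I)$ determines the pair $(\Sigma(a_\theta),x_d-\Sigma(a_\theta)x_1)$ up to $O(\delta)$, for all $x\in Z\cap\pi_\theta^{-1}I$. So the covering number in Lemma 4 is $O(\#\mathcal S)$, and the result follows. ∎

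### 2.3. Proof of Proposition 3 for $u\ge1$

This is a version of the $L^2$ argument of Falconer and D. Oberlin. Cover the cubes $\theta\times I$, for $(\theta,I)\in\mathcal S$, by dyadic cubes $Q$ with $\delta\le\ell(Q)\le1$, minimizing $H=\sum\ell(Q)^v$. Since $H\le\delta^v\#\mathcal S$, it suffices to prove $|m|\lessapprox H$.

Let $(a_Q,b_Q)$ be the lowest corner of $Q$. Let $\sigma_\rho$ put mass $\rho^v$ at this corner for each cube of side $\rho$ in the cover. Then $|\sigma_\rho|\le H$. By minimality, $\sigma_\rho$ gives mass at most $r^v$ to each dyadic $r$-cube with $\rho\le r\le1$.

Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-d,d]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Put $\psi_\rho=\rho^{-1}\psi(\cdot/\rho)$. If $(a_\theta,\pi_\theta x)\in Q$, then $|\pi_{a_Q}x-b_Q|\le d\ell(Q)$. The first factors of the cubes $Q$ arising in this way cover $\Theta_x$. As $\Theta_x$ is $u$-spread, for $m$-almost every $x$ we get
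$$1\le\sum_{Q:\,|\pi_{a_Q}x-b_Q|\le d\ell(Q)}\ell(Q)^u\le\sum_{\delta\le\rho\le1}\rho^\phi\int\psi_\rho(\pi_ax-b)\,d\sigma_\rho(a,b).\tag{4}$$

Take a Littlewood–Paley decomposition $\psi_\rho=\sum_{\rho\le r\le1}\psi_{\rho,r}$. Here $|\psi_{\rho,r}(y)|\lesssim r^{-1}(1+|y|/r)^{-2}$, and the frequencies of $\psi_{\rho,r}$ satisfy $|\lambda|\sim1/r$, or $|\lambda|\lesssim1$ when $r=1$. Choose a nonnegative Schwartz function $\chi$ on $\mathbb R^d$ with $\chi\ge1$ on the unit cube and $\hat\chi$ compactly supported. Put
$$h_{\rho,r}(x)=\chi(x)\int\psi_{\rho,r}(\pi_ax-b)\,d\sigma_\rho(a,b).$$

Split this integral according to the cube $\omega\in\mathcal D_r$ containing $a$. For $r<1$, the corresponding piece has Fourier support within $O(1)$ of $\{\lambda(-a_\omega,1):|\lambda|\sim1/r\}$. These sets have bounded overlap. For $r=1$ there is only one piece. Plancherel's theorem and the decay of $\chi$ and $\psi_{\rho,r}$ give
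$$\|h_{\rho,r}\|_2^2\lesssim r^{-1}\sum_{\omega\in\mathcal D_r}\sum_{\ell(I)=r}\sigma_\rho(\omega\times I)^2\le r^{v-1}H.$$

Since $h_{\rho,r}$ has frequencies $O(1/r)$, the ball condition on $m$ yields
$$\int|h_{\rho,r}|^2\,dm\lesssim r^{-2\kappa}\|h_{\rho,r}\|_2^2\lesssim r^{u-\phi-2\kappa}H\le r^{-2\phi}H\le\rho^{-2\phi}H,$$
where we used (1). Integrating (4) and applying Cauchy–Schwarz gives $|m|\lessapprox(|m|H)^{1/2}$, as required. ∎

## 3. An $L^p$ incidence theorem

Call a $\delta$-system **admissible** if, for all $\theta$, all $x\in X_\theta$ and all $r,\rho\ge\delta$,
$$m\{y:|y-x|\le r,\ |\pi_\theta(y-x)|\le\rho\}\le r^{n-\kappa}\rho^{1-\kappa}.\tag{5}$$
Nothing is assumed about the direction sets. Define
$$F_\theta(x)=\delta^{-1}m\{y\in X_\theta:|\pi_\theta(y-x)|\le\delta\}$$
and
$$\mathcal I=\delta^n\sum_\theta\int_{X_\theta}F_\theta^q\,dm\ \sim\ \delta^{n-q}\sum_{(\theta,I)\in\mathcal S}m(X_\theta\cap\pi_\theta^{-1}I)^p.$$

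**Theorem 5.** *Every admissible $\delta$-system satisfies $\mathcal I\lesssim_\varepsilon\delta^{-\varepsilon}|m|$.*

We first decompose an arbitrary direction set into spread pieces.

**Lemma 6.** *Let $1/\eta\ge2$ be an integer. There is $\zeta=\zeta(\eta,n)>0$ such that every $\Theta\subset\mathcal D_\delta$ has a partition into a set $\Theta^0$, with $\#\Theta^0\le\delta^{-2\eta}$, and sets*
$$\Theta^{u,\Delta},\qquad u\in\{\eta,2\eta,\dots,n-\eta\},\quad\Delta\in[\delta^{1-\zeta},1]\text{ dyadic},$$
*with the following property. For each $\omega\in\mathcal D_\Delta$, the part of $\Theta^{u,\Delta}$ inside $\omega$ has at most $(\Delta/\delta)^{u+2\eta}$ elements. If nonempty, it becomes $u$-spread when $\omega$ is rescaled to $[0,1)^n$.*

*Proof.* Put $J=n/\eta-1$, $\zeta=2^{-J}\eta$, $u_j=n-j\eta$ and $L_j=\delta^{-2^j\zeta}$. We arrange that after stage $j$, each dyadic cube $\omega$ with $\delta\le\ell(\omega)\le1$ contains at most $L_j(\ell(\omega)/\delta)^{u_j}$ remaining elements. This is trivial for $j=0$.

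At stage $j=1,\dots,J$, run through $\Delta=\delta,2\delta,\dots,1$. Whenever $\omega\in\mathcal D_\Delta$ violates the bound, move all its remaining elements to $\Theta^{u_j,\Delta}$. If there are $M$ of them and $D=\Delta/\delta$, then
$$L_{j-1}^2D^{u_j}=L_jD^{u_j}<M\le L_{j-1}D^{u_j+\eta}.$$
Thus $L_{j-1}<D^\eta$, which gives $M\le D^{u_j+2\eta}$ and $D\ge\delta^{-\zeta}$.

Each proper dyadic subcube $\omega'\subset\omega$ of side at least $\delta$ has already been processed. It therefore contains at most $L_j(\ell(\omega')/\delta)^{u_j}\le(\ell(\omega')/\Delta)^{u_j}M$ of these elements. This is the spread condition. After stage $J$, at most $L_J\delta^{-\eta}=\delta^{-2\eta}$ elements remain. ∎

*Proof of Theorem 5.* Let $\mathbf C(\delta)$ be the best constant in $\mathcal I\le\mathbf C(\delta)|m|$ for admissible $\delta$-systems. By (5), $F_\theta\lesssim\delta^{-\kappa}$ on $X_\theta$, so $\mathbf C(\delta)\lesssim\delta^{-n}$. Fix $\eta,\zeta$ as in Lemma 6. We will prove
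$$\mathbf C(\delta)\lessapprox\delta^{-2\eta}+\max_{\delta^{1-\zeta}\le\Delta\le1}(\Delta/\delta)^{(3q+2)\eta}\,\mathbf C(\Delta).\tag{6}$$
For small $\delta$, the factor $(\Delta/\delta)^\eta\ge\delta^{-\zeta\eta}$ absorbs the logarithmic loss. Induction on $\delta$ then gives $\mathbf C(\delta)\lesssim_\eta\delta^{-(3q+3)\eta}$, which proves the theorem.

**Step 1: pigeonholing.** Slabs with $m(X_\theta\cap\pi_\theta^{-1}I)\le\delta$ contribute $O(|m|)$ to $\mathcal I$. Shrinking the sets $X_\theta$ preserves admissibility. So, at a logarithmic cost, we may assume that this mass lies in $(A\delta,2A\delta]$ for every slab in $\mathcal S$, where $1\le A\lesssim\delta^{-\kappa}$. Put
$$W=\delta^n\sum_\theta m(X_\theta)=\delta^n\int\#\Theta_x\,dm(x).$$
We must bound $A^qW$, and we know that
$$\#\mathcal S\le\frac W{A\delta^d}.\tag{7}$$

Apply Lemma 6 to each $\Theta_x$. One of the $O(\log(2/\delta))$ classes contributes $\gtrapprox W$ to $W$. If it is the class $\Theta^0$, then
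$$A^qW\lessapprox\delta^{-n}\delta^{n-2\eta}|m|=\delta^{-2\eta}|m|.$$
Otherwise it is a class $(u,\Delta)$. Put $D=\Delta/\delta$. For $\omega\in\mathcal D_\Delta$, let $Y_\omega$ be the set of $x$ for which $\Theta_x^{u,\Delta}$ has an element inside $\omega$. With $V=\Delta^n\sum_\omega m(Y_\omega)$, we have
$$W\lessapprox D^{u+2\eta-n}V.\tag{8}$$

**Step 2: the estimate at scale $\Delta$ gives non-concentration.** For dyadic $r\in[1/D,1]$, let $Q_r(x)$ be the dyadic $r$-cube containing $x$. For $x\in Y_\omega$, put
$$K_{\omega,r}(x)=\frac{m\{y\in Y_\omega\cap Q_r(x):|\pi_\omega(y-x)|\le r\Delta\}}{\Delta\,r^{d-2\kappa}}.$$

Fix a dyadic $r$-cube $Q$ and rescale it to the unit cube. The images of the measure $d^{-1}r^{2\kappa-d}m|_Q$ and of the sets $Y_\omega\cap Q$ form an admissible $\Delta$-system. Indeed, if $x\in Y_\omega\cap Q$, then $x\in X_\theta$ for some $\theta\subset\omega$, and
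$$|\pi_\theta(y-x)-\pi_\omega(y-x)|\le nr\Delta\qquad(y\in Q).$$
Condition (5) for the new system with parameters $r',\rho'\ge\Delta$ thus follows from (5) for the old system with parameters $rr'$ and $dr\rho'$. Both are at least $\delta$.

The function $F_\omega$ of the new system is $K_{\omega,r}/d$. Applying the definition of $\mathbf C(\Delta)$ and summing over $Q$ and $r$ gives
$$\Delta^n\sum_\omega\int_{Y_\omega}\max_rK_{\omega,r}^q\,dm\lessapprox\mathbf C(\Delta)|m|.$$
By Chebyshev's inequality there is $K>0$ with
$$K^qV\lessapprox\mathbf C(\Delta)|m|\tag{9}$$
such that the sets $Y'_\omega=\{x\in Y_\omega:\max_rK_{\omega,r}(x)\le K\}$ satisfy $\Delta^n\sum_\omega m(Y'_\omega)\ge V/2$.

**Step 3: Proposition 3 inside each thick slab.** Fix $\omega$ and a dyadic interval $J=[b,b+\Delta)$. The affine map
$$\Psi(x)=\big(x',(\pi_\omega x-b)/\Delta\big)$$
sends $Z=Y'_\omega\cap\pi_\omega^{-1}J$ into $[0,1)^d$.

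For $1/D\le r\le1$, the preimage of a dyadic $r$-cube meets $O(1)$ dyadic $r$-cubes, and $\pi_\omega$ varies by at most $r\Delta$ on it. Its intersection with $Z$ therefore has mass $\lesssim K\Delta r^{d-2\kappa}$. Hence a fixed multiple of $(K\Delta)^{-1}\Psi_*(m|_Z)$ satisfies the ball condition of Proposition 3 at scale $1/D$.

For $\theta\subset\omega$, put $\tilde\theta=(\theta-a_\omega)/\Delta$. Then
$$\pi_\theta x=b+\Delta\,\pi_{\tilde\theta}(\Psi x).$$
Assign to $\Psi x$ the directions $\tilde\theta$ with $\theta\in\Theta_x^{u,\Delta}$ and $\theta\subset\omega$. They form a $u$-spread set. Proposition 3 now produces $\gtrsim D^{v-\eta}m(Z)/(K\Delta)$ slabs of $\mathcal S$.

Each slab $(\theta,I)$ arises for only one $\omega$ and $O(1)$ intervals $J$, because $|\pi_\theta x-\pi_\omega x|\le n\Delta$. Summing over $\omega$ and $J$, we get
$$\#\mathcal S\gtrsim\frac{D^{v-\eta}V}{K\Delta^d}.$$
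Comparison with (7) and (8) gives
$$A\lesssim KD^{d-v+\eta}\,W/V\lessapprox KD^{\phi+3\eta}.$$
Finally, $q\phi=n-u$, so (8) and (9) yield
$$A^qW\lessapprox K^qV\,D^{(3q+2)\eta}\lessapprox D^{(3q+2)\eta}\,\mathbf C(\Delta)|m|.$$
This proves (6). ∎

## 4. Random reflections: proof of Theorem 2

### 4.1. Choosing the set $E_0$

The next lemma is a localized pinned distance estimate of Falconer and Peres–Schlag type. As in [P], it uses the linearization of the squared distance.

**Lemma 7.** *Let $\mu$ be as in Theorem 2. There is a compact set $E_0\subset\operatorname{supp}\mu$ with $\mu(E_0)>0$ such that $\nu=\mu|_{E_0}$ satisfies*
$$(\nu\times\nu)\big\{(y,z):|y-x|\le r,\ |y-z|\le\tau,\ \big||y-x|-|z-x|\big|\le\delta\big\}\lesssim\delta\,r^s\tau^{s-1}\tag{10}$$
*for all $x\in E_0$, $0<\tau\le r$ and $\delta>0$.*

*Proof.* The support of $\mu$ has diameter at most one, so it suffices to treat dyadic $\tau\le r\le1$. For a dyadic $\tau$-cube $Q$, put
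$$\mathcal E_Q(x)=\int_{\mathbb R}\Big|\int_{3Q}e^{-2\pi i\lambda|y-x|^2}\,d\mu(y)\Big|^2d\lambda,\qquad U_{Q,r}=\{x:\operatorname{dist}(x,Q)\le r\}.$$
We claim that
$$\int_{U_{Q,r}}\mathcal E_Q\,d\mu\lesssim(r\tau)^{\alpha-1}\mu(3Q).\tag{11}$$

Place the origin at the centre of $Q$ and put $d\mu_\lambda(y)=e^{-2\pi i\lambda|y|^2}1_{3Q}(y)\,d\mu(y)$. The inner integral in $\mathcal E_Q(x)$ has modulus $|\widehat{\mu_\lambda}(-2\lambda x)|$. We show that
$$\int_{U_{Q,r}}|\widehat{\mu_\lambda}(-2\lambda x)|^2\,d\mu(x)\lesssim(r\tau)^\alpha(1+|\lambda|r\tau)^{d-2\alpha}\mu(3Q).\tag{12}$$
This is trivial when $|\lambda|r\tau\le1$.

Otherwise, the image of $\mu|_{U_{Q,r}}$ under $x\mapsto-2\lambda x$ is supported in $B(0,C|\lambda|r)$ and gives mass $O((|\lambda|\tau)^{-\alpha})$ to each ball of radius $1/\tau$. Since $\mu_\lambda$ is supported in $B(0,C\tau)$, its Fourier transform is reproduced by convolution with a Schwartz kernel at scale $1/\tau$. The left side of (12) is therefore at most a constant times
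$$\tau^d(|\lambda|\tau)^{-\alpha}\int|\widehat{\mu_\lambda}(\xi)|^2\Big(1+\frac{|\xi|}{|\lambda|r}\Big)^{-2d}d\xi.$$
For every $T>0$, the ball condition gives
$$\int_{|\xi|\le T}|\widehat{\mu_\lambda}|^2\lesssim T^d\iint_{3Q\times3Q}(1+T|y-z|)^{-2d}\,d\mu(y)\,d\mu(z)\lesssim T^{d-\alpha}\mu(3Q).$$
This proves (12). As $2\alpha-d>1$, integration in $\lambda$ proves (11).

Since $\alpha>s$, (11) shows that
$$\sum_{\tau\le r\le1}(r\tau)^{1-s}\sum_{\ell(Q)=\tau}1_{U_{Q,r}}(x)\,\mathcal E_Q(x)$$
is $\mu$-integrable. Choose a compact set $E_0\subset\operatorname{supp}\mu$ of positive measure on which it is bounded.

For a pair $(y,z)$ counted in (10), there is a cube $Q$ with $y,z\in3Q$ and $x\in U_{Q,r}$. Also $\big||y-x|^2-|z-x|^2\big|\le3r\delta$. By Plancherel and Cauchy–Schwarz, the pairs in $3Q\times3Q$ satisfying this inequality have measure $O(r\delta\,\mathcal E_Q(x))$. Summing over $Q$ proves (10). ∎

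### 4.2. Most reflections give non-concentration

Fix $\delta$. For $h\in G$, define the intersection measure
$$dm_h(x)=\delta^{-d}\nu(B(hx,3\delta))\,d\nu(x).$$
Integration in the translation variable gives
$$\int_G|m_h|\,dh\lesssim1.\tag{13}$$

Let $dw$ be normalized surface measure on $S^{d-1}$, and let $R_{w,t}$ be the reflection in the hyperplane $\{y\cdot w=t\}$. Put
$$S(x,w;r,\rho)=\{y:|y-x|\le r,\ |(y-x)\cdot w|\le\rho\}.$$
Let $L=C_0\log^2(2/\delta)$, where $C_0$ is a large constant. For $x\in E_0$, call $(x,w)$ **$h$-good** if
$$m_h(S(x,w;r,\rho))\le L\,r^{n-\kappa}\rho^{1-\kappa}\tag{14}$$
for all dyadic $\delta\le\rho\le r\le1$. In that case (14) holds for all $r,\rho\ge\delta$, with $O(L)$ in place of $L$.

**Lemma 8.** *Let $g\in G$ and $x\in E_0$ satisfy $\operatorname{dist}(gx,E_0)\le\delta$. For all $w$ in a set of measure at least $1/2$, the pair $(x,w)$ is $gR_{w,t}$-good whenever $|t-x\cdot w|\le\delta$.*

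*Proof.* Define $\tilde\nu(B)=\nu(gB)$ and put $R_w=R_{w,x\cdot w}$. For the values of $t$ in question, $|R_{w,t}y-R_wy|\le2\delta$ for every $y$. Hence
$$m_{gR_{w,t}}(S(x,w;r,\rho))\le M_{r,\rho}(w):=\delta^{-d}\int_{S(x,w;r,\rho)}\tilde\nu(B(R_wy,5\delta))\,d\nu(y).$$
By Markov's inequality and a union bound over $(r,\rho)$, it suffices to prove
$$\int M_{r,\rho}(w)\,dw\lesssim r^{n-\kappa}\rho^{1-\kappa}.\tag{15}$$

Place the origin at $x$. The measure $\tilde\nu$ satisfies (10) at every point of $g^{-1}E_0$, and one such point lies within $\delta$ of $x$. So both $\nu$ and $\tilde\nu$ satisfy (10) at $x$, for our fixed $\delta$ and all scales $r\ge\tau\ge\delta$. It follows that, for $\delta\le\tau\lesssim r'$,
$$(\nu\times\tilde\nu)\big\{(y,z):|y|\le r',\ |y-z|\le\tau,\ \big||y|-|z|\big|\le5\delta\big\}\lesssim\delta\,(r')^s\tau^{s-1}.\tag{16}$$
To see this, partition a ball $B(0,Cr')$ into intersections of $\tau$-cubes with concentric shells of width $\delta$. Each cell $c$ interacts with $O(1)$ cells. The left side of (16) is thus $O(\sum_c\nu(c)^2+\sum_c\tilde\nu(c)^2)$, and (10) bounds both sums.

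Next we claim that, for any $y,z$,
$$\mathbb P_w\big(|R_wy-z|\le5\delta\big)\lesssim\frac\delta{|y|+\delta}\Big(\frac\delta{|y-z|+\delta}\Big)^{d-2}.\tag{17}$$
Put $l=|y-z|$. The event says that $|2(y\cdot w)w-(y-z)|\le5\delta$. It implies $\big|2|y\cdot w|-l\big|\le5\delta$, and it confines $w$ to two caps of radius $O(\delta/(l+\delta))$. There are three cases.

* If $|y|\le20\delta$, the event is empty unless $l\le45\delta$, so (17) is trivial.
* If $l>|y|>20\delta$, the caps have measure $O((\delta/l)^{d-1})$, which suffices.
* If $|y|>20\delta$ and $l\le|y|$, then $|y\cdot w|\le\frac58|y|$. In polar coordinates about $y/|y|$, the polar angle lies in two intervals of length $O(\delta/|y|)$, away from the poles. On each latitude sphere, the caps have measure $O((\delta/(l+\delta))^{d-2})$. Multiplying these bounds gives (17).

If the event in (17) occurs and $y\in S(0,w;r,\rho)$, then
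$$|y|\le r,\qquad|y-z|\le\min(7\rho,\,2|y|+5\delta),\qquad\big||y|-|z|\big|\le5\delta.$$
Decompose according to $|y|+\delta\sim r'$ and $|y-z|+\delta\sim\tau$. By (16) and (17),
$$\int M_{r,\rho}\,dw\lesssim\sum_{r'\lesssim r}\sum_{\tau\lesssim\rho}\delta^{-d}\cdot\frac\delta{r'}\Big(\frac\delta\tau\Big)^{d-2}\cdot\delta(r')^s\tau^{s-1}=\sum_{r'\lesssim r}\sum_{\tau\lesssim\rho}(r')^{n-\kappa}\tau^{1-\kappa}.$$
Both exponents are positive, so (15) follows. ∎

### 4.3. Completion of the proof

Define the Radon transform of the good part of $m_h$ by
$$\mathcal R_h(w,t)=\delta^{-1}m_h\{x\in E_0:|x\cdot w-t|\le\delta,\ (x,w)\text{ is }h\text{-good}\}.$$
It vanishes for $|t|>2$. If $|x\cdot w-t|\le\delta$, then $B(gx,\delta)\subset B(gR_{w,t}x,3\delta)$. Lemma 8 and Fubini's theorem therefore give, for every $g\in G$,
$$f_\delta(g)\le\int_{S^{d-1}}\int_{-2}^2\mathcal R_{gR_{w,t}}(w,t)\,dt\,dw.$$
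Apply Hölder's inequality and integrate in $g$. For each $(w,t)$, the substitution $h=gR_{w,t}$ preserves Haar measure. Thus
$$\int_Gf_\delta^p\,dg\lesssim\int_G\iint\mathcal R_h(w,t)^p\,dt\,dw\,dh.\tag{18}$$

Fix $h$ and consider the directions $w=(-a,1)/\sqrt{1+|a|^2}$ with $a\in[0,1)^n$. Their images under signed permutations of the coordinates cover the sphere up to a null set. The argument below applies to each of these charts after the corresponding change of coordinates and a translation.

Put $m=m_h/(C_1L)$, where $C_1$ is a large constant. Let $X_\theta$ be the set of $x\in E_0$ at which (5) holds for all $r,\rho\ge\delta$. This system is admissible by definition.

For $a\in\theta$ and $y\in[-1,1]^d$, we have $|\pi_ay-\pi_\theta y|\le n\delta$. So if $(x,w)$ is $h$-good and $a\in\theta$, then (14) shows that $x\in X_\theta$. Also, $|x\cdot w-t|\le\delta$ implies $|\pi_\theta x-t\sqrt{1+|a|^2}|\lesssim\delta$. Hence the contribution of this chart to $\iint\mathcal R_h^p$ is at most a constant times
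$$L^p\delta^{n-q}\sum_{\theta,I}m(X_\theta\cap\pi_\theta^{-1}I)^p\lesssim_\varepsilon\delta^{-\varepsilon}|m_h|,$$
by Theorem 5. Together with (13) and (18), this proves Theorem 2. ∎

## 5. Proof of Theorem 1

Let
$$\mathcal O(E)=\{(gx_0,\dots,gx_k):g\in G,\ x_i\in E\}\subset\mathbb R^{d(k+1)}.$$
The tuples that do not affinely span $\mathbb R^d$ form an algebraic set of codimension $k-n$. On its complement, the edge-length map is, up to local diffeomorphisms, the projection onto the $N$-dimensional space of $G$-orbits.

So (a) follows if $\mathcal O(E)$ has positive Lebesgue measure. Similarly, if $\mathcal O(E)$ has Hausdorff codimension at most $c<k-n$, then $\dim_HT_k(E)\ge N-c$.

Scale and translate $E$ into $[0,1/d]^d$. Suppose $d-\dim_HE<\kappa\le n/d$, and choose $\alpha$ with $s<\alpha<\dim_HE$. Frostman's lemma provides a measure $\mu$ on $E$ as in Theorem 2. Let $\nu$ be the resulting restriction.

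Take a radial smooth probability density $\chi$ supported in $B(0,1/2)$. Put $\chi_\delta=\delta^{-d}\chi(\cdot/\delta)$ and $\nu_\delta=\nu*\chi_\delta$, and define
$$\Phi_\delta(g)=\int\nu_\delta(x)\nu_\delta(gx)\,dx.$$
Then $0\le\Phi_\delta\lesssim f_\delta\lesssim\delta^{-\kappa}$.

Let $U=\{g:|g0|\le1\}$. The measure
$$\Lambda=\int_U(g_*\nu)^{\otimes(k+1)}\,dg$$
is nonzero and supported on a compact subset of $\mathcal O(E)$. Since $\chi$ is radial,
$$\big\|\Lambda*\chi_\delta^{\otimes(k+1)}\big\|_2^2=\int_U\int_U\Phi_\delta(h^{-1}g)^{k+1}\,dg\,dh\lesssim\int_G\Phi_\delta^{k+1}\,dg.\tag{19}$$

**Proof of (a).** Choose $\kappa$ with $d-\dim_HE<\kappa<n/k$. Then $\kappa<n/d$ and $2<k+1<p$.

The Fourier decay of surface measure on the sphere gives
$$\int|\hat\nu(O\xi)|^2\,dO\lesssim\iint(|\xi||x-y|)^{-n/2}\,d\nu(x)\,d\nu(y)\lesssim|\xi|^{-n/2}.$$
Fix $0<\beta<\min(1,\alpha-\frac{d+1}2)$. Plancherel's theorem in the translation variable gives
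$$\begin{aligned}\|\Phi_\delta-\Phi_{2\delta}\|_{L^2(G)}^2&\lesssim\int|\hat\nu(\xi)|^2|\xi|^{-n/2}\,\big|\hat\chi(\delta\xi)^2-\hat\chi(2\delta\xi)^2\big|^2\,d\xi\\&\lesssim\delta^\beta\int|\hat\nu(\xi)|^2|\xi|^{\beta-n/2}\,d\xi\lesssim\delta^\beta.\end{aligned}$$
The last integral is finite because it is a multiple of the Riesz energy of $\nu$ of order $\frac{d+1}2+\beta<\alpha$.

By Theorem 2, $\|\Phi_\delta-\Phi_{2\delta}\|_p\lesssim_\varepsilon\delta^{-\varepsilon}$ for every $\varepsilon>0$. Hölder's inequality then gives $\|\Phi_\delta-\Phi_{2\delta}\|_{k+1}\lesssim\delta^{\beta'}$ for some $\beta'>0$. Summing over dyadic scales shows that the right side of (19) is bounded uniformly in $\delta$. Hence $\Lambda$ has an $L^2$ density, and $\mathcal O(E)$ has positive Lebesgue measure. ∎

**Proof of (b).** Choose $\kappa$ with $d-\dim_HE<\kappa\le n/d$. Now $p\le k+1$, so Theorem 2 and the bound $\Phi_\delta\lesssim\delta^{-\kappa}$ give
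$$\int_G\Phi_\delta^{k+1}\,dg\lesssim_\varepsilon\delta^{-\kappa(k+1-p)-\varepsilon}=\delta^{-(k\kappa-n)-\varepsilon}.$$
By (19), $\Lambda$ has finite Riesz energy of every positive order less than $d(k+1)-(k\kappa-n)$. So $\mathcal O(E)$ has codimension at most $k\kappa-n<k-n$. Letting $\kappa\downarrow d-\dim_HE$, we obtain
$$\dim_HT_k(E)\ge N-k(d-\dim_HE)+n=k\dim_HE-\tbinom{d-1}2.\qquad∎$$

**Proof of (c).** Write $\alpha=n+a$ with $0<a<1$. Take a rapidly increasing sequence of integers $M_j$ and put $\delta_j=M_j^{-1/a}/j$. Define
$$A=\bigcap_j\{t\in[0,1]:\operatorname{dist}(t,M_j^{-1}\mathbb Z)\le\delta_j\},\qquad E=[0,1]^n\times A.$$
If $M_j$ increases fast enough, the standard Cantor set computation [F, Chapter 4] gives $\dim_HA=a$. Hence $\dim_HE=\alpha$.

Consider points $x_i=(y_i,t_i)\in E$ for $0\le i\le k$. After an isometry of the first factor, we may assume that $y_0=0$ and that $y_i\in\mathbb R^{\min(i,n)}\times\{0\}$. The points $y_i$ are then described by $kn-\binom n2$ bounded parameters. The vector $(t_i-t_0)_{i=1}^k$ lies within $O(\delta_j)$ of one of $O(M_j^k)$ points.

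The edge lengths are Lipschitz functions of these data. So $T_k(E)$ is covered by
$$O\Big(M_j^k\,\delta_j^{-kn+\binom n2}\Big)=O\Big(j^{-ak}\,\delta_j^{-(k\alpha-\binom n2)}\Big)$$
balls of radius $\delta_j$. Letting $j\to\infty$ proves (c). When $\alpha=d-n/k$, the exponent $k\alpha-\binom n2$ equals $N$, so (a) fails at the endpoint. ∎

**Corollary 9.** *Let $k\ge d\ge2$, and let $\Gamma$ be a graph on $k+1$ vertices whose edge-length map on $(\mathbb R^d)^{k+1}$ has generic rank $r$. If $E$ is compact and $\dim_HE>d-\frac{d-1}k$, then the set of edge-length vectors of realizations of $\Gamma$ in $E$ has positive $\mathcal H^r$-measure. The threshold is sharp whenever $\Gamma$ is generically rigid, that is, whenever $r=N$.*

*Proof.* The set in question is the image of $\mathcal O(E)$, which has positive Lebesgue measure. Some $r$ of the edge lengths define a submersion outside a proper algebraic set, and this proves positivity. For sharpness, the set in question is a coordinate projection of $T_k(E)$, so Theorem 1(c) applies. ∎
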